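\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[all]{xy}
\usepackage[colorlinks,citecolor=red,linkcolor=cyan]{hyperref}

\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\tr}{tr}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Hd}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\set}[1]{\left\{{#1}\right\}}
\newcommand{\norm}[1]{\left\|{#1}\right\|}
\newcommand{\duality}[1]{\left<{#1}\right>}
\newcommand{\restricted}{\mathord{\upharpoonright}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
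\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Injective Lipschitz operators and the collapsing of null sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An injective Lipschitz map may have a non-injective linearisation between Lipschitz-free spaces. We show that on a space of finite Hausdorff dimension the map can always be chosen so that this does not happen: every proper metric space $M$ with $\Hd^{k+1}(M)=0$ admits a Lipschitz map $f\colon M\to\R^{2k+1}$ such that $\widehat f$ is injective. The number $2k+1$ is optimal, and the result applies to all complete doubling spaces. The main tool is a collapsing theorem: every compact $\Hd^{k+1}$-null subset of $\R^n$ is sent into finitely many $k$-planes by $1$-Lipschitz maps arbitrarily close to the identity. Its quantitative form also solves Laczkovich's problem in every dimension: each subset of $\R^n$ of positive Lebesgue measure can be mapped onto a cube by a Lipschitz map.
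\end{abstract}

\maketitle

\section{Introduction}

Every pointed metric space $M$ sits isometrically, as a linearly dense set $\delta_M(M)$, inside a Banach space $\F(M)$ called its \emph{Lipschitz-free space} (definitions are recalled in Section~\ref{ss:prelim}). This construction turns Lipschitz maps into operators. To a Lipschitz map $f\colon M\to N$ preserving the base points it assigns the \emph{Lipschitz operator} $\widehat f$, which is determined by the commutative diagram
$$\xymatrix{
M \ar[r]^f \ar[d]_{\delta_{M}}  & N \ar[d]^{\delta_{N}} \\
\F(M) \ar[r]_{\widehat{f}} & \F(N)
}$$

One would like to know which properties of $f$ survive in $\widehat f$; see \cite{FJLPPQ,GPP} for this programme. Garc\'ia-Lirola, Petitjean and Proch\'azka \cite{GPP} discovered that injectivity is surprisingly fragile. It survives if $M$ is compact and $\Hd^1(M)=0$. However, as soon as $M$ contains a bi-Lipschitz copy of a subset of $\R$ of positive measure, some Lipschitz injection defined on $M$ has a non-injective linearisation. So beyond very small spaces one cannot expect \emph{every} injection to work, and it is natural to ask whether \emph{some} injection into a simple target does. For separable $M$ and the target $\ell_2$ this is easy, and for nonseparable $M$ and the target $\ell_\infty$ the question is studied in \cite{AGP,CCV}. Here we deal with Euclidean targets.

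Our main result (Theorem~\ref{t:main}) is a linearised form of the Menger--N\"obeling embedding theorem: \emph{if $M$ is proper and $\Hd^{k+1}(M)=0$, then there is a Lipschitz map $f\colon M\to\R^{2k+1}$ such that $\widehat f$ is injective.} In fact, the polynomials in the $2k+1$ coordinates of $f$ are weak$^*$-dense in $\Lip_0(M)$. This covers every complete doubling space, including those with no bi-Lipschitz embedding into a Euclidean space. When $M$ is a compact subset of a Hilbert space, the smooth functions of $f$ even compute the norm of $\F(M)$ exactly (Theorem~\ref{t:hilbert}). The number $2k+1$ cannot be lowered, and Hausdorff dimension cannot be replaced by topological dimension (Section~\ref{s:counter}).

The proof rests on a geometric statement of independent interest (Theorem~\ref{t:collapse}): \emph{if $Z\subset\R^n$ is compact and $\Hd^{k+1}(Z)=0$, then there are $1$-Lipschitz maps, arbitrarily close to the identity, which send $Z$ into a finite union of $k$-planes.} We need the Lipschitz constant to be $1$ because we shall compose infinitely many such maps.

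Finally, the codimension one case of the collapsing theorem comes with an estimate of optimal order, and this gives a positive answer to a problem of Laczkovich \cite{Lacz}. Namely, \emph{for every $n$, every measurable subset of $\R^n$ of positive measure can be mapped onto $[0,1]^n$ by a Lipschitz map} (Theorem~\ref{t:cube}).

\subsection{Preliminaries on Lipschitz-free spaces}\label{ss:prelim}

We follow \cite{Weaver}. Let $M$ be a metric space with base point $0$. The real Lipschitz functions on $M$ vanishing at $0$ form a Banach space $\Lip_0(M)$, normed by the best Lipschitz constant $\Lip(\cdot)$. The space $\F(M)$ is the closed linear span in $\Lip_0(M)^*$ of the evaluation functionals $\delta_M(x)$. Its dual is $\Lip_0(M)$, and on bounded sets the weak$^*$ topology is that of pointwise convergence. If $0\in A\subset M$, then $\F(A)$ is canonically a subspace of $\F(M)$.

The adjoint of $\widehat f$ is the composition operator $C_f\colon g\mapsto g\circ f$. Hence we have the following criterion, which is \cite[Fact~2.4]{GPP}.

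\begin{fact}\label{f:dense}
Let $f\in\Lip_0(M,N)$. The operator $\widehat f$ is injective exactly when $C_f(\Lip_0(N))$ is weak$^*$-dense in $\Lip_0(M)$.
\end{fact}

A subspace $S\subset\Lip_0(M)$ is \emph{$1$-norming} if $\norm{\mu}=\sup_{u\in B_S}\duality{u,\mu}$ for all $\mu\in\F(M)$. This holds whenever $B_S$ is pointwise dense in $B_{\Lip_0(M)}$, and it implies that $S$ is weak$^*$-dense.

\subsection{Embeddings and null sets: earlier work}

By Szpilrajn's theorem, a separable metric space with $\Hd^{k+1}(M)=0$ has topological dimension at most $k$. By the Menger--N\"obeling theorem it therefore embeds topologically into $\R^{2k+1}$; see \cite{HW}. Le Donne \cite{LeDonne} proved that compact spaces of finite Hausdorff dimension admit Lipschitz injections into Euclidean spaces. In view of \cite{GPP}, this says nothing about the linearisation. At the other extreme, $\widehat f$ is an isomorphic embedding only when $f$ is bi-Lipschitz, and such maps need not exist even for doubling spaces \cite{Laakso}, or for doubling subsets of a Hilbert space \cite{OpenAI}. Assouad's theorem \cite{Assouad} provides them only after snowflaking, which changes the free space. Finite generation of Lipschitz algebras has also been considered in connection with differentiability in metric spaces \cite{Gong,Schioppa}.

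As for collapsing, the Federer--Fleming projection \cite{FF} pushes a compact $\Hd^{k+1}$-null set into a $k$-dimensional skeleton, but gives no uniform bound on the Lipschitz constant. Bate's perturbation theorems \cite{Bate} control the Lipschitz constant and make the measure of the image small. For null subsets of the line, collapsing by $1$-Lipschitz maps is elementary and is used in \cite[Lemma~4.8]{GPP}. In the plane, null sets can be covered by thin Lipschitz strips, and contracting such strips solves Laczkovich's problem for $n=2$. This solution is due to Preiss; see \cite{ACP,Matousek}. For $n\geq3$ the problem is recorded as open in \cite{ACP,BK,KMZ}, and we know of no published solution. Related results on null sets in higher dimensions have been announced by Cs\"ornyei and Jones, as reported in \cite{DPR}.

We replace the strips by a single tropical hypersurface. Passing a hypersurface through given points by counting coefficients is the basic step of the polynomial method (see e.g.\ \cite{Guth}), and its tropical version is well known \cite{RST}. We combine it with Moreau's proximal map \cite{Moreau}, which contracts a neighbourhood of the hypersurface and increases no distance.

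\medskip
\noindent\textbf{Notation.}
We write $B(x,r)$ for closed balls and $[Z]_r=\set{x:d(x,Z)\leq r}$. A metric space is \emph{proper} if its closed balls are compact. The symbol $\Hd^s$ denotes $s$-dimensional Hausdorff measure, $\lambda$ denotes Lebesgue measure, and $k$ is always a non-negative integer. The space $\R^n$ carries the Euclidean norm $|\cdot|$. A \emph{$k$-plane} is an affine subspace of dimension at most $k$. The \emph{displacement} of a self-map $\psi$ of a Hilbert space is
\[\Delta(\psi)=\sup_x\norm{\psi(x)-x}.\]
Clearly $\Delta(\psi_1\circ\psi_2)\leq\Delta(\psi_1)+\Delta(\psi_2)$. Smooth means $C^\infty$.

\section{Collapsing null sets}\label{s:collapse}

We call a continuous map $\psi\colon\R^n\to\R^n$ \emph{piecewise affine} if there are finitely many affine maps $T_1,\dots,T_m$ with $\psi(x)\in\set{T_1x,\dots,T_mx}$ for every $x$. This class is stable under compositions and Cartesian products. Its members send finite unions of $k$-planes into finite unions of $k$-planes.

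\begin{definition}
A compact set $Z\subset\R^n$ is \emph{$k$-collapsible} if, for every $\delta>0$, there is a piecewise affine $1$-Lipschitz map $\psi\colon\R^n\to\R^n$ with $\Delta(\psi)\leq\delta$ which sends some neighbourhood of $Z$ into a finite union of $k$-planes.
\end{definition}

\subsection{The case of codimension one}

The next lemma is the source of all our results.

\begin{lemma}\label{l:tropical}
Let $y_1,\dots,y_m\in\R^n$ and $r>0$. There is a piecewise affine $1$-Lipschitz map $\phi\colon\R^n\to\R^n$ with
\[\Delta(\phi)\leq4\sqrt n\,r\,m^{1/n}\]
which sends $\bigcup_{i=1}^mB(y_i,r)$ into a finite union of affine hyperplanes.
\end{lemma}

\begin{proof}
Consider the grid $\Pi_0=4r\cdot\set{0,1,\dots,\lfloor m^{1/n}\rfloor}^n$. It has more than $m$ points. They are at mutual distance at least $4r$ and have norm at most $4\sqrt n\,r\,m^{1/n}$. Fix $t>0$ with $\log(\#\Pi_0)<4r^2t$. The linear system
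\[\sum_{p\in\Pi_0}a_p\,e^{t\duality{p,y_i}}=0,\qquad i=1,\dots,m,\]
has more unknowns than equations, so it has a non-zero real solution $(a_p)$. Let $\Pi=\set{p\in\Pi_0:a_p\neq0}$ and
\[A_p(y)=\duality{p,y}+t^{-1}\log|a_p|,\qquad p\in\Pi.\]
The equations give $e^{tA_p(y_i)}\leq\sum_{q\in\Pi\setminus\set p}e^{tA_q(y_i)}$ for all $i$ and all $p\in\Pi$. By the choice of $t$,
\begin{equation}\label{e:tie}
\forall i,\ \forall p\in\Pi,\ \exists q\in\Pi\setminus\set p,\qquad A_p(y_i)-A_q(y_i)<4r^2.
\end{equation}

Now put
\[\ell_p(x)=A_p(x)+\tfrac12|p|^2,\qquad w(x)=\max_{p\in\Pi}\ell_p(x),\]
and let $S(x)$ be the set of those $p\in\Pi$ for which $\ell_p(x)=w(x)$. The function $w$ is convex and its subdifferential at $x$ is $\conv S(x)$. Let $\phi(y)$ be the unique minimiser of $x\mapsto w(x)+\frac12|x-y|^2$. The optimality condition reads
\begin{equation}\label{e:prox}
y-\phi(y)\in\conv S(\phi(y)),
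\end{equation}
and it gives the required bound on $\Delta(\phi)$. Since the subdifferential is monotone, \eqref{e:prox} also yields
\[|\phi(y)-\phi(y')|^2\leq\duality{y-y',\phi(y)-\phi(y')},\]
so $\phi$ is $1$-Lipschitz.

To see that $\phi$ is piecewise affine, fix a point $p_S$ in each non-empty $S\subset\Pi$, and let $L_S$ be the set of points at which all the $\ell_p$, $p\in S$, agree. If $S(\phi(y))=S$, then $\phi(y)\in L_S$. Moreover, by \eqref{e:prox}, the vector $y-p_S-\phi(y)$ lies in the span of $S-p_S$, which is orthogonal to $L_S$. Thus $\phi(y)$ is the orthogonal projection of $y-p_S$ onto $L_S$, and there are only finitely many sets $S$.

Finally, let $y\in B(y_i,r)$ and $x=\phi(y)$. We claim that $S(x)$ has at least two elements. Suppose that $S(x)=\set p$. Then $y=x+p$ by \eqref{e:prox}, and for every $q\in\Pi\setminus\set p$ we get
\begin{align*}
A_p(y)-A_q(y)&=\ell_p(x)-\ell_q(x)-\tfrac12|p|^2+\tfrac12|q|^2+\duality{p-q,p}\\
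&=\ell_p(x)-\ell_q(x)+\tfrac12|p-q|^2\geq\tfrac12|p-q|^2.
\end{align*}
As $|y-y_i|\leq r$ and $|p-q|\geq4r$, it follows that
\[A_p(y_i)-A_q(y_i)\geq|p-q|\big(\tfrac12|p-q|-r\big)\geq4r^2\]
for all such $q$. This contradicts \eqref{e:tie}. So $x$ belongs to one of the hyperplanes $\set{\ell_p=\ell_q}$, $p\neq q$.
\end{proof}

\begin{proposition}\label{p:codim1}
Let $Z\subset\R^n$ be compact and let $\delta>2n\,\lambda(Z)^{1/n}$. There is a piecewise affine $1$-Lipschitz map $\phi\colon\R^n\to\R^n$ with $\Delta(\phi)\leq\delta$ which sends a neighbourhood of $Z$ into a finite union of affine hyperplanes.
\end{proposition}

\begin{proof}
We may assume that $Z\neq\emptyset$. Let $m_j$ be the number of closed dyadic cubes of side $2^{-j}$ which meet $Z$. Their union is a neighbourhood of $Z$, and $m_j2^{-jn}\to\lambda(Z)$ because $Z$ is compact. Apply Lemma~\ref{l:tropical} to the centres of these cubes, with $r=\sqrt n\,2^{-j-1}$. The displacement is at most $2n(m_j2^{-jn})^{1/n}$, which is less than $\delta$ for large $j$.
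\end{proof}

\subsection{The case of arbitrary codimension}

We lower the dimension one step at a time. The following observation allows us to treat each plane separately.

\begin{lemma}\label{l:union}
A finite union of $k$-collapsible sets is $k$-collapsible.
\end{lemma}

\begin{proof}
It is enough to consider two sets $Z_1$ and $Z_2$. Let $\delta>0$. Choose $\psi_1$ as in the definition for $Z_1$, with $\Delta(\psi_1)\leq\delta/2$. Let $0<\eta\leq\delta/2$ be such that $\psi_1([Z_1]_{2\eta})$ lies in a finite union of $k$-planes. Then choose $\psi_2$ for $Z_2$, with $\Delta(\psi_2)\leq\eta$.

The map $\psi_1\circ\psi_2$ is piecewise affine and $1$-Lipschitz, and its displacement is at most $\delta$. It sends $[Z_1]_\eta$ into $\psi_1([Z_1]_{2\eta})$. It sends a neighbourhood of $Z_2$ into the image under $\psi_1$ of a finite union of $k$-planes. Both of these sets lie in finite unions of $k$-planes.
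\end{proof}

\begin{theorem}\label{t:collapse}
Every compact set $Z\subset\R^n$ with $\Hd^{k+1}(Z)=0$ is $k$-collapsible.
\end{theorem}

\begin{proof}
The identity shows that $Z$ is $j$-collapsible for $j\geq n$. So we assume that $Z$ is $(j+1)$-collapsible, where $k\leq j<n$, and we prove that it is $j$-collapsible.

Let $\delta>0$. Take a piecewise affine $1$-Lipschitz map $\psi_1$ with $\Delta(\psi_1)\leq\delta/2$ and $\psi_1(Z)\subset L_1\cup\dots\cup L_m$, where the $L_i$ are affine subspaces of dimension $j+1$. Each set $Z_i=\psi_1(Z)\cap L_i$ is compact and $\Hd^{j+1}$-null.

We claim that $Z_i$ is $j$-collapsible. After a rigid motion, $\R^n=\R^{j+1}\times\R^{n-j-1}$ and $L_i=\R^{j+1}\times\set0$. On the first factor we use the map $\phi$ given by Proposition~\ref{p:codim1}, whose displacement is as small as we wish. On the second factor we use the map $\sigma$ which applies $s\mapsto\operatorname{sign}(s)\max\set{|s|-\eta,0}$ to each coordinate, for a small $\eta>0$. Since $\sigma$ vanishes near $0$, the product $\phi\times\sigma$ proves the claim.

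By Lemma~\ref{l:union}, the set $\psi_1(Z)$ is $j$-collapsible. Let $\psi_2$ be a corresponding map with $\Delta(\psi_2)\leq\delta/2$, and let $V$ be the corresponding neighbourhood of $\psi_1(Z)$. Then $\psi_2\circ\psi_1$ sends the neighbourhood $\psi_1^{-1}(V)$ of $Z$ into a finite union of $j$-planes.
\end{proof}

\section{Lipschitz maps onto cubes}\label{s:cube}

Before returning to free spaces, we apply Proposition~\ref{p:codim1} to Laczkovich's problem. The last step, from a collapsing map to a surjection, follows the scheme of the planar solution \cite{ACP,Matousek}.

\begin{theorem}\label{t:cube}
Let $Q=[0,1]^n$, let $A\subset Q$ be compact, and suppose that
\[2n\,\lambda(Q\setminus A)^{1/n}<\delta<\tfrac12.\]
Then there is a $1$-Lipschitz map $\phi\colon\R^n\to Q_\delta:=[\delta,1-\delta]^n$ such that $\phi(A)=Q_\delta$.\\
In particular, every measurable subset of $\R^n$ of positive measure can be mapped onto $[0,1]^n$ by a Lipschitz map.
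\end{theorem}

\begin{proof}
For $j\in\N$, let $Z_j=\set{x\in Q:d(x,A)\geq1/j}$. This is a compact subset of $Q\setminus A$. By Proposition~\ref{p:codim1} there is a $1$-Lipschitz map $\phi_j$ with $\Delta(\phi_j)\leq\delta$ such that $\phi_j(Z_j)$ lies in a finite union of hyperplanes.

If $z\in Q_\delta$, then $y\mapsto z+y-\phi_j(y)$ is a continuous self-map of $Q$. By Brouwer's theorem it has a fixed point $y$, and then $\phi_j(y)=z$. Thus
\[Q_\delta\subset\phi_j(Q)\subset\phi_j([A]_{1/j})\cup\phi_j(Z_j).\]
The set $\phi_j([A]_{1/j})$ is compact and $\phi_j(Z_j)$ is nowhere dense. Therefore $Q_\delta\subset\phi_j([A]_{1/j})$, and so $Q_\delta\subset[\phi_j(A)]_{1/j}$.

By the Arzel\`a--Ascoli theorem, a subsequence of $(\phi_j)$ converges locally uniformly to a $1$-Lipschitz map $\phi_\infty$. Since $A$ is compact, $Q_\delta\subset\phi_\infty(A)$. We obtain $\phi$ by composing $\phi_\infty$ with the nearest point projection onto $Q_\delta$.

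For the last statement, let $\lambda(E)>0$ and choose a compact subset $E'\subset E$ of positive measure. By Lebesgue's density theorem, after a translation and a dilation the set $A=E'\cap Q$ satisfies $2n\,\lambda(Q\setminus A)^{1/n}<1/4$. Taking $\delta=1/4$, we get $\phi(E)=Q_{1/4}$, and it remains to rescale.
\end{proof}

\begin{corollary}\label{c:dichotomy}
Let $A\subset\R^n$ be compact. The following are equivalent:
\begin{enumerate}[$(i)$]
\item $\lambda(A)=0$;
\item $A$ is $(n-1)$-collapsible;
\item $[0,1]^n$ is not a Lipschitz image of $A$.
\end{enumerate}
\end{corollary}

\begin{proof}
The implication $(i)\implies(ii)$ is Proposition~\ref{p:codim1}, the implication $(i)\implies(iii)$ is clear, and $(iii)\implies(i)$ is Theorem~\ref{t:cube}.

$(ii)\implies(i)$. Let $\psi_j$ be maps as in the definition with $\Delta(\psi_j)\to0$. At almost every point of $A$, the matrix $D\psi_j$ is a singular contraction, so $\tr D\psi_j\leq n-1$ there. On the other hand, $D\psi_j$ tends to the identity matrix weakly$^*$ in $L_\infty$. Integrating over $A$ gives $n\lambda(A)\leq(n-1)\lambda(A)$.
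\end{proof}

\section{Metric spaces where injectivity can be achieved}\label{s:main}

We now construct injective Lipschitz operators. In view of Fact~\ref{f:dense}, the task is to find a single map $f$ from which every Lipschitz function can be approximately read off, with control of the Lipschitz constant. We handle one function at a time, using modifications of $f$ which do not spoil the previous steps.

Throughout this section, $H=\ell_2$ and $D=2k+1$, and $\mathcal S$ denotes the set of smooth Lipschitz maps from $H$ to $\R^D$.

\subsection{Perturbations}

\begin{definition}
Let $F\in\mathcal S$ and $\delta>0$. A \emph{$\delta$-perturbation} of $F$ is a map of the form
\[F'=F\circ\psi+h,\]
where $\psi\colon H\to H$ is smooth and $1$-Lipschitz with $\Delta(\psi)\leq\delta$, and $h\in\mathcal S$ satisfies $\norm h_\infty+\Lip(h)\leq\delta$.
\end{definition}

Such a map belongs to $\mathcal S$ and satisfies
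\begin{equation}\label{e:pert}
\Lip(F')\leq\Lip(F)+\delta,\qquad\norm{F'-F}_\infty\leq(\Lip(F)+1)\delta.
\end{equation}
Moreover, a $\delta'$-perturbation of a $\delta$-perturbation of $F$ is a $(\delta+\delta')$-perturbation of $F$. Indeed,
\[(F\circ\psi+h)\circ\psi'+h'=F\circ(\psi\circ\psi')+(h\circ\psi'+h').\]
This is where it matters that the maps $\psi$ are $1$-Lipschitz.

\begin{definition}
Let $F\in\mathcal S$, let $Z\subset H$ be compact, let $u\colon H\to\R$ be Lipschitz and let $\eps>0$. We say that \emph{$F$ $\eps$-recovers $u$ on $Z$} if there are $g\in C_c^\infty(\R^D)$ and a Lipschitz function $v\colon H\to\R$ such that
\[\norm{v-u}_\infty<\eps,\qquad\Lip(v)<\Lip(u)+\eps,\]
and $v=g\circ F$ on a neighbourhood of $Z$. The pair $(g,v)$ is then called a \emph{witness}.
\end{definition}

No bound is imposed on $g$ itself. Nevertheless, recovery is stable under perturbations.

\begin{lemma}\label{l:stable}
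Let $F\in\mathcal S$ and $g\in C_c^\infty(\R^D)$. Let $v\colon H\to\R$ be a Lipschitz function which agrees with $g\circ F$ on a set $V$. There is a constant $C$ with the following property. For every $\delta>0$ and every $\delta$-perturbation $F'$ of $F$, there is $v'\colon H\to\R$ such that
\[\norm{v'-v}_\infty\leq C\delta,\qquad\Lip(v')\leq\Lip(v)+C\delta,\]
and $v'(x)=g(F'(x))$ whenever $B(x,\delta)\subset V$.
\end{lemma}

\begin{proof}
Write $F'=G+h$ with $G=F\circ\psi$, and put
\[v'=v\circ\psi+e,\qquad e=g\circ(G+h)-g\circ G.\]
If $\psi(x)\in V$, then $v'(x)=g(F'(x))$. We have $\Lip(v\circ\psi)\leq\Lip(v)$, $\norm{v\circ\psi-v}_\infty\leq\Lip(v)\delta$ and $\norm e_\infty\leq\Lip(g)\delta$. Finally, the derivative of $e$ is
\[\big(g'\circ(G+h)-g'\circ G\big)G'+\big(g'\circ(G+h)\big)h',\]
and its norm is at most $\big(\Lip(g')\Lip(F)+\Lip(g)\big)\delta$.
\end{proof}

The maps $\psi$ will be supplied by the following fact. If $L\subset H$ is a finite-dimensional affine subspace, we denote by $\pi_L$ the orthogonal projection onto $L$.

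\begin{fact}\label{f:extend}
Let $\phi\colon L\to L$ be smooth and $1$-Lipschitz, and let $\eta>0$. There is a smooth $1$-Lipschitz map $\psi\colon H\to H$ with $\Delta(\psi)\leq\Delta(\phi)+\eta$ which agrees with $\phi\circ\pi_L$ on $[L]_{\eta/2}$.
\end{fact}

\begin{proof}
Mollifying $t\mapsto\max\set{t-\eta,0}$, we get a smooth function $\beta$ on $[0,\infty)$ which vanishes on $[0,\eta/2]$ and satisfies $0\leq\beta'\leq1$ and $t-\eta\leq\beta(t)\leq t$. The radial map $s(z)=\beta(\norm z)z/\norm z$, with $s(0)=0$, is smooth and $1$-Lipschitz, and $\Delta(s)\leq\eta$. Put
\[\psi(x)=\phi(\pi_Lx)+s(x-\pi_Lx).\]
The increments of the two summands are orthogonal, so $\psi$ is $1$-Lipschitz. The other properties are clear.
\end{proof}

\subsection{The case of finite unions of planes}

For a single plane we only need Whitney's embedding theorem.

\begin{lemma}\label{l:plane}
Let $Z$ be a compact subset of a $k$-plane $L\subset H$. Let $F\in\mathcal S$, let $u\colon H\to\R$ be Lipschitz and let $\eps,\delta>0$. Then some $\delta$-perturbation of $F$ $\eps$-recovers $u$ on $Z$.
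\end{lemma}

\begin{proof}
Since $D\geq2\dim L+1$, smooth embeddings of a closed ball of $L$ into $\R^D$ are $C^1$-dense among smooth maps (see \cite[Chapter~2]{Hirsch}). So there is $h_0\in C_c^\infty(L,\R^D)$ with $\norm{h_0}_\infty+\Lip(h_0)\leq\delta/2$ such that $F_1=F+h_0\circ\pi_L$ restricts to a smooth embedding of an open neighbourhood of $Z$ in $L$.

Mollify $u$ in the directions parallel to $L$. This gives $\tilde u\colon H\to\R$ such that $\tilde u\restricted_L$ is smooth, $\Lip(\tilde u)\leq\Lip(u)$ and $\norm{\tilde u-u}_\infty<\eps/2$. A smooth function on an embedded submanifold agrees, on any given compact subset, with a test function on the ambient space. Hence there are $g\in C_c^\infty(\R^D)$ and a neighbourhood $O$ of $Z$ in $L$ such that $g\circ F_1=\tilde u$ on $O$.

Let $0<\eta\leq\delta/2$ satisfy $\Lip(u)\eta<\eps/2$, and let $\psi$ be given by Fact~\ref{f:extend} for $\phi=Id_L$. Then $\psi$ sends a neighbourhood of $Z$ in $H$ into $O$. Therefore $F_1\circ\psi$ is a $\delta$-perturbation of $F$ which $\eps$-recovers $u$ on $Z$, with witness $(g,\tilde u\circ\psi)$.
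\end{proof}

Different planes may intersect, so their witnesses have to be glued. We do this by recovering, on each new plane, the function already obtained on the previous ones.

\begin{lemma}\label{l:planes}
Lemma~\ref{l:plane} remains true when $Z$ is a compact subset of a finite union of $k$-planes.
\end{lemma}

\begin{proof}
We use induction on the number $m$ of planes. Let $m\geq2$ and write $Z=Y\cup X$, where $Y$ is a compact subset of a union of $m-1$ planes and $X$ is a compact subset of one plane. We may assume that both are non-empty. By the induction hypothesis, some $\delta/3$-perturbation $F_1$ of $F$ $(\eps/2)$-recovers $u$ on $Y$, with witness $(g_1,v_1)$. Fix $\rho>0$ such that $v_1=g_1\circ F_1$ on $[Y]_{4\rho}$, and put
\[X_0=\set{x\in X:d(x,Y)\geq\rho}.\]

\smallskip
\emph{Step 1: separating $Y$ from $X_0$.} These two compact sets are disjoint and lie in a finite-dimensional subspace. So there is a smooth Lipschitz function $\chi\colon H\to[0,1]$ which equals $0$ on $Y$ and $1$ on $X_0$. The set $F_1(Y)-F_1(X_0)$ is covered by finitely many Lipschitz images of $\R^{2k}$, hence it is null in $\R^{2k+1}$. Pick a vector $a$ outside this set and let $F_2=F_1+\chi a$. Then
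\[F_2(Y)\cap F_2(X_0)=\emptyset.\]
We take $a$ so small that $F_2$ is a $\delta/3$-perturbation of $F_1$ and that Lemma~\ref{l:stable} provides a function $v_2$ with
\begin{equation}\label{e:v2}
v_2=g_1\circ F_2\text{ on }[Y]_{3\rho},\quad\norm{v_2-u}_\infty<\eps/2,\quad\Lip(v_2)<\Lip(u)+\eps/2.
\end{equation}
Fix $\theta\in C_c^\infty(\R^D)$ with values in $[0,1]$, equal to $1$ near $F_2(Y)$ and to $0$ near $F_2(X_0)$.

\smallskip
\emph{Step 2: recovering $v_2$ on $X$.} Let $0<\eta\leq\min\set{1,\rho,\delta/3}$. By Lemma~\ref{l:plane}, some $\eta$-perturbation $F_3$ of $F_2$ $\eta$-recovers $v_2$ on $X$, with witness $(g_2,w)$. By Lemma~\ref{l:stable}, there is a function $v_3$ with
\[v_3=g_1\circ F_3\text{ on }[Y]_{2\rho},\quad\norm{v_3-v_2}_\infty\leq C\eta,\quad\Lip(v_3)\leq\Lip(v_2)+C\eta,\]
where $C\geq1$ does not depend on $\eta$. Let $\tau=\theta\circ F_3$. By \eqref{e:pert} we have $\Lip(\tau)\leq C':=\Lip(\theta)(\Lip(F_2)+1)$. Also by \eqref{e:pert}, if $\eta$ is small then $\tau=1$ near $Y$ and $\tau=0$ near $X_0$.

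\smallskip
\emph{Step 3: gluing.} Define
\[g=\theta g_1+(1-\theta)g_2,\qquad v=\tau v_3+(1-\tau)w.\]
We check that $v=g\circ F_3$ near every point of $Z$.
\begin{itemize}
\item Near $Y$ we have $\tau=1$ and $v_3=g_1\circ F_3$.
\item Near $X_0$ we have $\tau=0$ and $w=g_2\circ F_3$.
\item Near a point of $X\setminus X_0$ we have both $v_3=g_1\circ F_3$ and $w=g_2\circ F_3$.
\end{itemize}
Next, $\norm{v-v_2}_\infty\leq C\eta$. From the identity
\begin{align*}
v(x)-v(y)={}&\tau(x)\big(v_3(x)-v_3(y)\big)+(1-\tau(x))\big(w(x)-w(y)\big)\\
&+\big(\tau(x)-\tau(y)\big)\big(v_3(y)-w(y)\big)
\end{align*}
we obtain $\Lip(v)\leq\Lip(v_2)+C\eta+C'(C+1)\eta$. In view of \eqref{e:v2}, for small $\eta$ the map $F_3$ $\eps$-recovers $u$ on $Z$. It is a $\delta$-perturbation of $F$.
\end{proof}

\subsection{The case of compact subsets of a Hilbert space}

Here is where the collapsing theorem enters.

\begin{proposition}\label{p:recover}
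Let $K\subset H$ be compact with $\Hd^{k+1}(K)=0$. Let $F\in\mathcal S$, let $u\colon H\to\R$ be Lipschitz and let $\eps,\delta>0$. Then some $\delta$-perturbation of $F$ $\eps$-recovers $u$ on $K$.
\end{proposition}

\begin{proof}
Fix $\eta>0$ with $4\eta\leq\delta$ and $(1+3\Lip(u))\eta<\eps$. Choose a finite-dimensional subspace $L$ with $K\subset[L]_{\eta/2}$. The compact set $\pi_L(K)$ is $\Hd^{k+1}$-null. By Theorem~\ref{t:collapse}, there is a $1$-Lipschitz map $\phi\colon L\to L$ with $\Delta(\phi)\leq\eta$ such that $Z=\phi(\pi_L(K))$ lies in a finite union of $k$-planes.

By Lemma~\ref{l:planes}, some $\eta$-perturbation $F_1$ of $F$ $\eta$-recovers $u$ on $Z$. Let $(g,v)$ be a witness, so that $v=g\circ F_1$ on an open subset $V$ of $H$ containing $Z$. Mollifying $\phi$, we get a smooth $1$-Lipschitz map $\tilde\phi\colon L\to L$ with $\Delta(\tilde\phi)\leq2\eta$ and $\tilde\phi(\pi_L(K))\subset V$. Fact~\ref{f:extend} then gives a smooth $1$-Lipschitz map $\psi\colon H\to H$ with $\Delta(\psi)\leq3\eta$ and $\psi(K)\subset V$.

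Now $F_1\circ\psi$ is a $4\eta$-perturbation of $F$, and $v\circ\psi=g\circ F_1\circ\psi$ on the neighbourhood $\psi^{-1}(V)$ of $K$. Moreover,
\[\Lip(v\circ\psi)<\Lip(u)+\eta,\qquad\norm{v\circ\psi-u}_\infty\leq\eta+3\eta\Lip(u).\]
So $(g,v\circ\psi)$ is the required witness.
\end{proof}

\begin{theorem}\label{t:hilbert}
Let $K$ be a compact subset of a Hilbert space with $\Hd^{k+1}(K)=0$. Every $1$-Lipschitz map from $K$ to $\R^{2k+1}$ can be uniformly approximated by $1$-Lipschitz maps $f\colon K\to\R^{2k+1}$ with the following property:
\begin{enumerate}
\item[$(*)$] every $1$-Lipschitz function $u\colon K\to\R$ is a uniform limit of $1$-Lipschitz functions of the form $g\circ f$, where $g\in C_c^\infty(\R^{2k+1})$.
\end{enumerate}
In particular, if such an $f$ is translated so that $f(0)=0$, then $C_f(\Lip_0(\R^{2k+1}))$ is $1$-norming and $\widehat f$ is injective.
\end{theorem}

\begin{proof}
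We may assume that $K\subset H$. Extend the given map to $H$ by Kirszbraun's theorem, compose it with a suitable finite rank orthogonal projection, mollify, and multiply by a constant slightly less than $1$. In this way we approximate it on $K$ by some $F_0\in\mathcal S$ with $\Lip(F_0)<1$. Fix $\delta_1>0$, as small as we wish, with $\Lip(F_0)+2\delta_1\leq1$.

Let $(u_j)$ be a sequence of $1$-Lipschitz functions on $H$ such that every $1$-Lipschitz function on $K$ is the uniform limit on $K$ of a subsequence of $(u_j)$. It exists by the separability of $C(K)$ and McShane's extension theorem.

Suppose that $F_{j-1}$ and $\delta_j$ have been chosen. By Proposition~\ref{p:recover}, there is a $\delta_j$-perturbation $F_j$ of $F_{j-1}$ which $(1/j)$-recovers $u_j$ on $K$, with witness $(g_j,v_j)$. By Lemma~\ref{l:stable}, we can choose $0<\delta_{j+1}\leq\delta_j/2$ so small that every $2\delta_{j+1}$-perturbation $G$ of $F_j$ satisfies
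\begin{equation}\label{e:limit}
\Lip(g_j\circ G\restricted_K)\leq1+\frac1j,\qquad\sup_K|g_j\circ G-u_j|\leq\frac1j.
\end{equation}

For $i>j\geq0$, the map $F_i$ is a $2\delta_{j+1}$-perturbation of $F_j$. Taking $j=0$ and using \eqref{e:pert}, we see that $\Lip(F_i)\leq1$ for all $i$, and hence that $\norm{F_i-F_{i-1}}_\infty\leq2\delta_i$. So $(F_i)$ converges uniformly to a $1$-Lipschitz map $f$ with $\norm{f-F_0}_\infty\leq4\delta_1$.

For each $j\geq1$, the inequalities \eqref{e:limit} hold with $G=F_i$ for all $i>j$, and therefore with $G=f$. Thus the functions $\frac j{j+1}\,g_j\circ f$ are $1$-Lipschitz on $K$, and a subsequence of them converges uniformly to any prescribed $1$-Lipschitz function. This proves $(*)$. The last statement follows after subtracting the values at the base point.
\end{proof}

\subsection{The general case}

A general metric space need not embed bi-Lipschitz into a Hilbert space. This is not an obstacle, because a composition of injective operators is injective and Lipschitz maps preserve $\Hd^{k+1}$-null sets.

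\begin{lemma}\label{l:reduction}
Let $M$ be a proper metric space. There are a compact set $K\subset H$ and a surjective map $J\in\Lip_0(M,K)$ such that $\widehat J$ is injective.
\end{lemma}

\begin{proof}
The compactly supported elements of $B_{\Lip_0(M)}$ form a subset of the separable space $C_0(M)$, so they contain a uniformly dense sequence $(u_i)$. Any $u\in B_{\Lip_0(M)}$ is the pointwise limit, as $R\to\infty$, of the functions
\[\max\set{-t_R,\min\set{u,t_R}},\qquad t_R=\max\set{R-d(\cdot,0),0}.\]
These are compactly supported and belong to $B_{\Lip_0(M)}$. Hence $(u_i)$ is weak$^*$-dense in $B_{\Lip_0(M)}$.

Choose $c_i>0$ with $\sum_ic_i(1+\norm{u_i}_\infty)\leq1$ and put $J(x)=(c_iu_i(x))_i$. The map $J$ is $1$-Lipschitz, and $J(x)\to0=J(0)$ as $d(x,0)\to\infty$. Since $M$ is proper, $K=J(M)$ is compact. Every $u_i$ lies in the range of $C_J$, so $\widehat J$ is injective by Fact~\ref{f:dense}.
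\end{proof}

\begin{theorem}\label{t:main}
Let $M$ be a proper metric space with $\Hd^{k+1}(M)=0$. Then there is a bounded map $f=(f_1,\dots,f_{2k+1})\in\Lip_0(M,\R^{2k+1})$ such that
\[\widehat f\colon\F(M)\to\F(\R^{2k+1})\]
is injective. More precisely, the polynomials in $f_1,\dots,f_{2k+1}$ without constant term are weak$^*$-dense in $\Lip_0(M)$.
\end{theorem}

\begin{proof}
Let $J\colon M\to K$ be given by Lemma~\ref{l:reduction}. Then $\Hd^{k+1}(K)=0$. Let $f_K\in\Lip_0(K,\R^{2k+1})$ be a map with property $(*)$ of Theorem~\ref{t:hilbert}, and put $f=f_K\circ J$.

Suppose that $\mu\in\F(M)$ annihilates $P\circ f$ for every polynomial $P$ with $P(0)=0$. Smooth functions are $C^1$-limits of polynomials on a closed ball containing $f_K(K)$. So $\widehat J(\mu)$ annihilates $g\circ f_K-g(0)$ for every $g\in C_c^\infty(\R^{2k+1})$. By $(*)$ we get $\widehat J(\mu)=0$, and hence $\mu=0$. This proves the weak$^*$-density. Since $f(M)$ is bounded, each $P\circ f$ lies in the range of $C_f$, and Fact~\ref{f:dense} shows that $\widehat f$ is injective.
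\end{proof}

Complete doubling spaces are proper and have finite Hausdorff dimension. This gives the following consequence.

\begin{corollary}\label{c:doubling}
Let $M$ be a complete doubling metric space, and let $s$ be its Hausdorff dimension. Then there is a Lipschitz map $f\colon M\to\R^{2\lfloor s\rfloor+1}$ with injective linearisation.
\end{corollary}

\section{Counter-examples and optimality}\label{s:counter}

We now show that several natural strengthenings of Theorem~\ref{t:main} are false. The first one concerns the dimension of the target.

\begin{example}
\emph{For every $k\geq1$, there is a compact metric space $M$ with $\Hd^{k+1}(M)=0$ such that no Lipschitz map $M\to\R^{2k}$ has an injective linearisation.}

Indeed, let $M$ be the $k$-skeleton of a Euclidean simplex of dimension $2k+2$. By the van Kampen--Flores theorem \cite[Theorem~5.1.1]{BU}, no continuous map from $M$ to $\R^{2k}$ is injective. If $f(x)=f(y)$ with $x\neq y$, then $\delta_M(x)-\delta_M(y)\in\ker\widehat f$.
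\end{example}

There is also an obstruction which has nothing to do with topology.

\begin{proposition}\label{p:rank}
Let $A\subset\R^n$ be compact with $\lambda(A)>0$, and let $m<n$. Then $\widehat f$ is non-injective for every $f\in\Lip_0(A,\R^m)$.
\end{proposition}

\begin{proof}
We may assume that the base point of $A$ is the origin. Extend $f$ to a Lipschitz map on $\R^n$. For almost every $x$, let $P(x)$ be the orthogonal projection onto $\ker Df(x)$. It depends measurably on $x$, and its trace is at least $1$. So there is a basis vector $e$ with $\int_A\duality{P(x)e,e}dx>0$. Define
\[\mu(u)=\int_A\duality{\nabla u(x),P(x)e}dx,\qquad u\in\Lip_0(A).\]
Here $\nabla u$ is the gradient of any Lipschitz extension of $u$; almost everywhere on $A$, it does not depend on the extension.

If a bounded sequence $(u_j)$ converges pointwise to $u$, then every subsequence has a further subsequence whose extensions, taken with the same Lipschitz constants, converge locally uniformly to an extension of $u$. The gradients then converge weakly$^*$ in $L_\infty$, so $\mu(u_j)\to\mu(u)$. Since $\F(A)$ is separable, the Banach--Dieudonn\'e theorem shows that $\mu\in\F(A)$. Testing on $u=\duality{\cdot,e}$, we see that $\mu\neq0$.

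Finally, let $g\in\Lip_0(\R^m)$. For almost every $x$ we have $f(x+tP(x)e)-f(x)=o(t)$, so the derivative of $g\circ f$ at $x$ in the direction $P(x)e$ vanishes. Thus $\mu(g\circ f)=0$ for all $g$, that is, $\widehat f(\mu)=0$.
\end{proof}

\begin{example}
\emph{There is a totally disconnected compact subset $M$ of $\ell_2$ such that no Lipschitz map from $M$ into a Euclidean space has an injective linearisation.}

Let $C\subset[0,1]$ be a Cantor set of positive measure containing $0$, and let $M=\prod_{i\geq1}2^{-i}C$. For every $n$, the space $M$ contains a compact subset $A_n$ of $\R^n$ of positive measure with $0\in A_n$. If $f\in\Lip_0(M,\R^m)$, then $\widehat f$ is non-injective on $\F(A_{m+1})$ by Proposition~\ref{p:rank}. So the hypothesis of Theorem~\ref{t:main} cannot be replaced by a bound on the topological dimension.
\end{example}

\begin{remark}
One cannot require in Corollary~\ref{c:doubling} that $\widehat f$ have closed range, or that $\widehat f^{\,**}$ be injective. By \cite[Corollary~6.2]{GPP}, either condition would force $f$ to be bi-Lipschitz, and this is ruled out by the examples in \cite{Laakso,OpenAI}.
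\end{remark}

\section{Final remarks and open questions}

Properness was used only in Lemma~\ref{l:reduction}, to obtain a compact image. Compactness matters because Lemma~\ref{l:tropical} deals with finitely many balls, and we have not been able to remove it.

\begin{question}
Let $M$ be a complete metric space with $\Hd^{k+1}(M)=0$. Is there a Lipschitz map from $M$ to $\R^{2k+1}$ with injective linearisation?
\end{question}

For compact subsets of a Hilbert space we obtained a $1$-norming range for $C_f$. For general $M$, the passage through Lemma~\ref{l:reduction} gives only weak$^*$-density.

\begin{question}
Does every compact doubling space admit a Lipschitz map $f$ into a Euclidean space such that the range of $C_f$ is norming?
\end{question}

Finally, the map $\phi$ of Theorem~\ref{t:cube} is onto, so its linearisation has dense range. As observed in \cite[Section~7]{GPP}, surjectivity of a Lipschitz map does not pass to its linearisation in general.

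\begin{question}
Let $A\subset\R^n$ be a compact set of positive measure. Is there a Lipschitz map $\phi\colon A\to[0,1]^n$ such that $\widehat\phi$ is surjective?
\end{question}

\end{document}
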